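\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}\newcommand{\X}{\mathcal X}\newcommand{\F}{\mathcal F}
\newcommand{\g}{\mathfrak g}\newcommand{\ft}{\mathfrak t}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}

\title{Galois groups of Airy integrals in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a polynomial of degree at least three in $n$ variables with nonsingular leading form. We determine, up to scalars, the differential Galois group of the integrals $\int e^{f(x)-\xi\cdot x}dx$ over rapid decay cycles. No genericity is assumed. The case $n=1$ is due to N.~Katz. If the variables of $f$ cannot be separated, the group is special linear, symplectic or orthogonal, except for one explicit family of quintics in two variables, for which it is $\Spin_{10}$. We deduce the monodromy of the corresponding exponential sums in large characteristic. We also deduce that the Schwinger--Dyson equations generate all algebraic differential equations for the generating function of $\phi^4$ theory on a connected finite lattice.
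\end{abstract}

\section{Introduction}

Let $f\in\C[x_1,\dots,x_n]$ have degree $d\ge3$, and assume that its leading form has no critical point other than $0$. The \emph{Airy integrals} of $f$ are the entire functions
\begin{equation}\label{eq:airy}
\xi\longmapsto\int_\gamma P(x)\,e^{f(x)-\xi\cdot x}\,dx ,
\end{equation}
where $P$ is a polynomial and $\gamma$ is an $n$-cycle along which the exponential decays rapidly. They solve an integrable connection of rank $N=(d-1)^n$ on $\C^n$, with an irregular singularity at infinity. All solutions arise in this way, by the duality between de Rham cohomology and rapid decay homology. This duality is due to S.~Bloch and H.~Esnault on curves \cite{BE}, and to M.~Hien on surfaces \cite{H1} and in general \cite{H2}. The algebraic relations among the functions \eqref{eq:airy} are therefore governed by the differential Galois group of the connection.

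For $n=1$, N.~Katz showed that this group is special linear or symplectic up to scalars (\cite{K1}; see also \cite{K3}). He proved the analogous statement for exponential sums in \cite{K2}. In several variables, monodromy groups are known for much larger families, in which the perturbations of $f$ can take independent values at any four points \cite{K4}. Linear forms cannot do so at the vertices of a parallelogram, and the answer for \eqref{eq:airy} does depend on $f$. To our knowledge it has remained undetermined for every $n\ge2$.

The same question arises in lattice field theory, where \eqref{eq:airy} is the generating function of the correlation functions. S.~Weinzierl \cite{W} used twisted cohomology to reduce the correlation functions linearly to finitely many, and differential equations for these were derived in \cite{GRW}. J.~C.~Sampedro \cite{Sa} recently studied the Galois action on such integrals in a continuum limit. These reductions leave open whether further relations exist.

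Our main result, Theorem \ref{thm:main}, gives the derived group of the Galois group for every $f$ as above. Three things happen for $n\ge2$ that do not happen on the line. Separation of variables produces tensor products. Odd polynomials in an even number of variables produce orthogonal groups. Finally, one family of quintics in two variables has the group $\Spin_{10}$, in a half-spin representation. It contains the product of the equations of the five sides of a regular pentagon. The applications to lattice theories and to exponential sums are Corollary \ref{cor:lattice} and Theorem \ref{thm:sums}.

The proof takes place at the hyperplane at infinity. Stationary phase identifies the weights of the Galois group with the critical points of $f-\xi\cdot x$. These are all conjugate, so the representation is minuscule. The critical points also form a complete intersection, and to leading order they are a linear image of the set of weights. Very few minuscule representations allow this.

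The torus we use is the exponential torus of J.-P.~Ramis (see \cite{PS}), and such tori are basic to Katz's calculations. The passage from conjugate weights to minuscule representations is familiar from other monodromy problems, for example \cite{LS,JKLM}. In Section \ref{sec:sums} we use the moment method of M.~Larsen and Katz \cite{K4}.

\medskip\noindent\textbf{Conventions.} We put $r=d-1$, $N=r^n$, $\zeta=\exp(2\pi\sqrt{-1}/r)$ and $K=\C(\xi_1,\dots,\xi_n)$. The leading form of $f$ is $f_d$, and $q=\operatorname{grad}f_d$. For Picard--Vessiot theory with several commuting derivations we refer to \cite[Appendix D]{PS}.

\section{Airy connections and their periods}

\subsection{The connection}

The map $q:\C^n\to\C^n$ is finite of degree $N$. The ring $\C[x]$ is free over $\C[q_1,\dots,q_n]$, with a homogeneous basis $P_1,\dots,P_N$ that contains all monomials of degree less than $r$. If $\xi$ is a regular value, the $P_\alpha$ restrict to a basis of the functions on $q^{-1}(\xi)$. Expanding a polynomial in this basis gives the following.

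\begin{lemma}\label{lem:fibre}
Let $\xi$ be a regular value of $q$. The polynomials of degree at most $r$ that vanish on $q^{-1}(\xi)$ are the linear combinations of the $q_j-\xi_j$. In particular, no nonzero polynomial of degree less than $r$ vanishes there.
\end{lemma}

Write $f_{,j}=\partial f/\partial x_j$. The \emph{Airy connection} of $f$ is
\[
\A=\A_f=\C[x,\xi]\Big/\sum_j(\partial_{x_j}+f_{,j}-\xi_j)\,\C[x,\xi],
\qquad \nabla_j=\partial_{\xi_j}-x_j .
\]
As a vector space $\A=\C[x]$, with $\xi_j$ acting as $\partial_{x_j}+f_{,j}$ and $\nabla_j$ as $-x_j$. Filtering by degree shows that $\A$ is free over $\C[\xi]$ on the $P_\alpha$. It is the Fourier transform of the simple $D$-module $\C[x]e^f$, so $\A_K=\A\otimes K$ is irreducible. Since the Fourier transform commutes with duality up to a sign,
\begin{equation}\label{eq:dual}
\A_f^\vee\cong\A_{\check f},\qquad \check f(x)=-f(-x).
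\end{equation}

\subsection{The Galois group and statement of the main result}

Integration identifies the rapid decay homology in degree $n$ with the $N$-dimensional space $V$ of solutions of $\A$ (\cite{H1,H2}, and \cite{HR} for the dependence on parameters). The functions \eqref{eq:airy} thus generate a Picard--Vessiot extension of $K$. Let $G\subset\mathrm{GL}(V)$ be its Galois group.

A meromorphic function on $\C^n$ that is algebraic over $K$ is rational, so $G$ is connected. As $V$ is irreducible, the derived group $G'$ is semisimple and $G\subset\C^\times G'$. We write $\g'$ for its Lie algebra.

We call two polynomials \emph{equivalent} if they differ by an affine change of variables and the addition of an affine function. These operations change $\A$ by an affine substitution in $\xi$ and a twist of rank one, so they preserve $G'$.

\begin{definition}
The polynomial $f$ is
\begin{enumerate}
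\item \emph{decomposable} if, after a linear change of variables, it is a sum of two polynomials in disjoint nonempty sets of variables;
\item \emph{symmetric} if $f(x^0+x)+f(x^0-x)$ is constant for some $x^0$;
\item \emph{exceptional} if $n=2$ and $f$ is equivalent, for some $a\ne0$ and $b,c\in\C$, to
\[
f_{a,b,c}=\frac{x^5+y^5}{5}+ax^2y^2+\frac{bx^3+cy^3}{3}+\frac a2(cx^2+by^2)-a^3xy .
\]
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:main}
Let $f$ be an indecomposable polynomial of degree $d\ge3$ in $n$ variables whose leading form has no critical point other than $0$. Then
\[
G'=\begin{cases}
\Sp_N&\text{if $f$ is symmetric and $n$ is odd,}\\
\SO_N&\text{if $f$ is symmetric and $n$ is even,}\\
\Spin_{10}\subset\SL_{16}&\text{if $f$ is exceptional,}\\
\SL_N&\text{otherwise.}
\end{cases}
\]
\end{theorem}

\begin{remark}\label{rem}
(i) The theorem determines $G'$ for decomposable $f$ too. In that case $\A$ is the external tensor product of the connections of the indecomposable summands. Letting one group of variables vary at a time shows that $G'$ is the tensor product of their groups.

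(ii) One has $5f_{a,0,0}+a^5=\prod_{\eta^5=1}(\eta x+\eta^{-1}y+a)$. This is the pentagon of the introduction.

(iii) The Hessian determinant of a diagonal form $\sum\lambda_jx_j^d$ is a nonzero multiple of $(x_1\cdots x_n)^{d-2}$. Hence diagonalizing coordinates are unique up to order and scaling. For the same reason, any decomposition of a polynomial with this leading form comes from a partition of these coordinates. So the term $ax^2y^2$ makes $f_{a,b,c}$ indecomposable. This term is unchanged by translation, so $f_{a,b,c}$ is not symmetric.
\end{remark}

\section{The local structure at infinity}

\subsection{Critical points and formal solutions}

Put $E=r\sum\xi_j\partial_{\xi_j}$. An element $c$ of the algebraic closure $\bar K$ has \emph{degree} $k$ if $Ec=kc$. Let $L$ be the field of formal series $\sum_{k\le k_0}c_k$, where $k\in\frac12\Z$ and $c_k\in\bar K$ has degree $k$. It is a differential field with constants $\C$. Expansion at infinity embeds $K$ in $L$.

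The equation $q(z)=\xi$ has $N$ simple solutions $z_i\in\bar K^n$, all of degree one. We index them by a set $\X$. By Hensel's lemma there is a unique $x_i\in L^n$ with leading term $z_i$ and $\operatorname{grad}f(x_i)=\xi$. Let $H_i$ be the Hessian matrix of $f$ at $x_i$, choose $\delta_i\in L$ with $\delta_i^2=\det H_i$, and put
\[
S_i=f(x_i)-\xi\cdot x_i=\sum_{k\le d}S_{i,k}.
\]
Then $\operatorname{grad}_\xi S_i=-x_i$ and $\operatorname{grad}_\xi S_{i,d}=-z_i$. When convenient, we regard the finitely many algebraic functions under discussion as holomorphic functions near a general point $\xi^0$. This identifies $\X$ with $q^{-1}(\xi^0)$.

\begin{lemma}\label{lem:pert}
Suppose that $f-\tilde f$ has degree $k<d$ and leading form $g$. Then the critical values of $f$ and $\tilde f$ satisfy $S_i-\tilde S_i=g(z_i)+(\text{terms of degree}<k)$.
\end{lemma}

\begin{proof}
For $\tilde f+t(f-\tilde f)$, the coefficients of the critical point $x_i(t)$ are polynomials in $t$, and its leading term is $z_i$. The $t$-derivative of the critical value is $(f-\tilde f)(x_i(t))$. Integrate from $0$ to $1$.
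\end{proof}

The group $\mathrm{Gal}(\bar K/K)$ acts on $L$ coefficientwise. A further automorphism $\tau$ of $L$ multiplies the term of degree $k$ by $\exp(2\pi\sqrt{-1}\,k/r)$. Let $\Gamma$ be the group generated by all these automorphisms. It fixes $K$, commutes with the derivations and permutes the $x_i$.

The resulting action on $\X$ is transitive, because the source of $q$ is irreducible. The automorphism $\tau$ induces the permutation $w$ with
\begin{equation}\label{eq:w}
z_{wi}=\zeta z_i .
\end{equation}

Let $M$ be a Picard--Vessiot extension of $L$ generated by elements $e^{S_i}$ with $d\,e^{S_i}=e^{S_i}dS_i$. The next lemma is the formal version of stationary phase. Its proof is given in the appendix.

\begin{lemma}\label{lem:phase}
There are $\C[\xi]$-linear maps $\ell_i:\A\to L$, $i\in\X$, with the following properties.
\begin{enumerate}
\item The map $I_i=e^{S_i}\delta_i^{-1}\ell_i$ is a solution: $I_i\circ\nabla_j=\partial_{\xi_j}\circ I_i$.
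\item If $P\in\C[x]$ is homogeneous of degree $k$, then $\ell_i(P)=P(z_i)+(\text{terms of degree}<k)$.
\item $\sigma\circ\ell_i=\ell_{\sigma i}$ for $\sigma\in\Gamma$.
\end{enumerate}
\end{lemma}

The matrix $(P_\alpha(z_i))$ is invertible, so the $\ell_i$ are linearly independent over $L$. By uniqueness of Picard--Vessiot extensions, we may take the $I_i$ as a basis of $V$. Every differential automorphism of $M$ over $K$ then induces an element of $G$.

\subsection{Weights and critical points}

We identify diagonal matrices in the basis $(I_i)$ with functions on $\X$. Let $\ft$ be the space of diagonal matrices in $\g'$, and put $\Lambda=\ft+\C\cdot1$.

\begin{proposition}\label{prop:torus}
\begin{enumerate}
\item For $k\ge1$ and $\xi$ near $\xi^0$, the function $i\mapsto S_{i,k}(\xi)$ belongs to $\Lambda$. The $n$ coordinates of $i\mapsto z_i(\xi)$ are linearly independent elements of $\ft$.
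\item The space $\ft$ is a Cartan subalgebra, and the $I_i$ have distinct weights. A general linear combination of the coordinates is a regular element of $\ft$.
\item The group $\Gamma$ acts on $\X$ through elements of the Weyl group. In particular, the Weyl group is transitive on the weights of $V$.
\end{enumerate}
\end{proposition}

\begin{proof}
The group $\mathrm{Gal}(M/L)$ is a closed diagonal subgroup of $G$. Suppose that the character with exponents $(m_i)\in\Z^\X$ is trivial on it. Then $u=\exp\sum m_iS_i$ lies in $L$. The series $Eu/u$ has no term of positive degree, so $\sum m_iS_{i,k}=0$ for $k\ge1$. A closed diagonal group is defined by the characters that vanish on it. Its Lie algebra therefore contains the functions $i\mapsto S_{i,k}(\xi)$, and these lie in $\Lambda$.

Differentiating in $\xi$ for $k=d$ shows that the coordinates of $z_i$ lie in $\Lambda$. They have sum zero by \eqref{eq:w}, so they lie in $\ft$. They are independent by Lemma \ref{lem:fibre}. This proves (1).

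A general linear combination of the coordinates has $N$ distinct values. It is thus a semisimple element of $\g'$ whose centralizer is $\ft$. This proves (2).

Each $\sigma\in\Gamma$ permutes the $S_i$, and hence extends to a differential automorphism of $M$. The extension sends $I_i$ to a constant multiple of $I_{\sigma i}$. Up to a scalar, the resulting element of $G$ lies in $G'$, and it normalizes $\ft$. This proves (3).
\end{proof}

\subsection{Invariant bilinear forms}

\begin{proposition}\label{prop:form}
The group $G'$ preserves a nonzero bilinear form on $V$ if and only if $f$ is symmetric. The form is then $(-1)^n$-symmetric.
\end{proposition}

\begin{proof}
An invariant form is nondegenerate and unique up to a factor. It therefore gives a subconnection of rank one in $\A_K\otimes\A_K$, which extends to a subbundle of $\A\otimes\A$ on $\C^n$. This subbundle has a generator $\beta$ with $\nabla\beta=dh\otimes\beta$ for a polynomial $h(\xi)$.

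Choose $i,j$ with $(\ell_i\otimes\ell_j)(\beta)\ne0$. Then $S_i+S_j-h$ is the logarithm of an element of $L$, so it has no term of positive degree. The $\xi_j$ have degree $r$, and $d<2r$, so $h$ is affine. After a translation in $x$ we may assume $h=0$.

Now $\beta$ gives an isomorphism $\A_{\check f}\to\A_f$, by \eqref{eq:dual}. It is $\C[x]$-linear, hence a scalar. It also commutes with the $\xi_j$, so $f-\check f$ is constant and $f$ is symmetric.

Conversely, let $f$ be symmetric. We may assume that it is odd. Then \eqref{eq:dual} provides a horizontal $\beta\neq0$. Define $\bar\imath$ by $x_{\bar\imath}=-x_i$, so that $S_{\bar\imath}=-S_i$ and $H_{\bar\imath}=-H_i$. The values $(I_i\otimes I_j)(\beta)$ are constant, which gives
\[
(\ell_i\otimes\ell_j)(\beta)=0\quad(j\ne\bar\imath),\qquad
(\ell_i\otimes\ell_{\bar\imath})(\beta)=c_i\det H_i\quad(c_i\in\C).
\]
By Lemma \ref{lem:phase}(3) and transitivity, all $c_i$ are equal. Since $\det H_{\bar\imath}=(-1)^n\det H_i$, interchanging the two factors multiplies $\beta$ by $(-1)^n$.
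\end{proof}

\section{Determination of the global group}

\subsection{Tensor products and separation of variables}

\begin{proposition}\label{prop:simple}
If $f$ is indecomposable, then $\g'$ is simple.
\end{proposition}

\begin{proof}
Suppose that $\g'$ is not simple. Then $V$ is a tensor product, and $\X=\X'\times\X''$ with both factors of size at least two. The Weyl group acts on each factor separately. Every element of $\Lambda$ is \emph{additive}, meaning that it is the sum of a function on $\X'$ and a function on $\X''$. In particular
\[
z_{(i,j)}=u_i+v_j ,
\]
where $u_i$ is the mean of $z_{(i,j)}$ over $j$ and $v_j$ is the mean over $i$. By \eqref{eq:w} and Proposition \ref{prop:torus}(3), the sets $\{u_i\}$ and $\{v_j\}$ are each stable under multiplication by $\zeta$ and under $\mathrm{Gal}(\bar K/K)$.

We first separate the variables in $f_d$. The polynomial $s\mapsto q(su_i+v_j)-\xi$ vanishes at all $r$-th roots of unity, so it equals $(s^r-1)q(u_i)$. Let $\mathsf H$ be the Hessian matrix of $f_d$. The coefficients of $1$, $s^{r-1}$ and $s$ give
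\begin{equation}\label{eq:sep}
q(u_i)+q(v_j)=\xi,\qquad \mathsf H(u_i)v_j=0,\qquad \mathsf H(v_j)u_i=0 .
\end{equation}
Thus $q(u_i)$ is independent of $i$, and hence is a rational function of $\xi$. It is integral over $\C[\xi]$ and homogeneous of the same degree as $\xi$. So there is a constant matrix $\Pi$ with
\[
q(u_i)=\Pi\xi,\qquad q(v_j)=(1-\Pi)\xi .
\]

The Jacobian matrix $B=\partial u_i/\partial\xi$ is a mean of matrices $\mathsf H(z_{(i,j)})^{-1}$, so it is symmetric. From $\mathsf H(u_i)B=\Pi$ and \eqref{eq:sep} we obtain $\Pi^{\mathsf T}v_j=B\mathsf H(u_i)v_j=0$. In the same way $(1-\Pi^{\mathsf T})u_i=0$.

Put $U'=\ker(1-\Pi^{\mathsf T})$ and $U''=\ker\Pi^{\mathsf T}$. These spaces meet only in $0$. Both are nonzero, because the $u_i$ are distinct and so are the $v_j$. As $\xi$ varies, $u_i+v_j$ fills an open set, so $\C^n=U'\oplus U''$. Moreover $q(u_i)\cdot v_j=q(v_j)\cdot u_i=0$, and Euler's identity gives
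\[
f_d(u_i+v_j)=\tfrac1d\big(q(u_i)+q(v_j)\big)\cdot(u_i+v_j)=f_d(u_i)+f_d(v_j).
\]
Hence $f_d$ is the sum of a form on $U'$ and a form on $U''$. The sets $\{u_i\}$ and $\{v_j\}$ are the fibres of their gradient maps.

Now choose coordinates $x=(x',x'')$ adapted to $U'\oplus U''$. Let $\tilde f$ be obtained from $f$ by deleting all mixed monomials. Its critical values are additive. Suppose that $f\ne\tilde f$, and let $g$ be the leading form of $f-\tilde f$. By Lemma \ref{lem:pert} and Proposition \ref{prop:torus}(1), the restriction of $g$ to $\X'\times\X''$ is additive.

The monomials of $g$ are mixed and have degree at most $r$. Therefore $g\in\C[x']_{<r}\otimes\C[x'']_{<r}$. By Lemma \ref{lem:fibre}, each factor injects into the functions on the corresponding fibre, and it still does so modulo constants. Hence $g=0$, a contradiction. Thus $f=\tilde f$ is decomposable.
\end{proof}

\subsection{The minuscule representations}

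We use three classical results.

\begin{itemize}
\item[(M)] \cite[Ch.~VIII, \S7.3]{B}. Suppose that the Weyl group of a simple Lie algebra is transitive on the weights of a nontrivial irreducible representation. Then the image is $\mathfrak{sl}_N$, $\mathfrak{sp}_N$ or $\mathfrak{so}_N$, or the representation is one of the following:
$\bigwedge^k\C^m$ with $2\le k\le m-2$; the spin representation of $B_m$, $m\ge3$; a half-spin representation of $D_m$, $m\ge5$; a representation of $E_6$ of dimension $27$; the representation of $E_7$ of dimension $56$.
\item[(S)] \cite[Theorems 3.4 and 4.2]{Sp}. The dimension of the $\zeta$-eigenspace of a Weyl group element is at most the number of fundamental degrees divisible by $r$. If the eigenspace contains a regular vector, the centralizer of the element acts on it as a reflection group with exactly these degrees.
\item[(EG)] \cite{E,Gy}. For $2\le k\le m-2$, the number $\binom mk$ is not an $n$-th power with $n\ge3$.
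\end{itemize}

\begin{proposition}\label{prop:min}
Let $f$ be indecomposable, and suppose that $G'$ is not $\SL_N$, $\Sp_N$ or $\SO_N$. Then $n=2$, $d=5$, and $G'=\Spin_{10}$ in a half-spin representation. The leading form is diagonal in suitable coordinates $x,y$. In these coordinates the coefficient of $x^2y^2$ in $f$ is nonzero, and $\Lambda$ is spanned by the restrictions to $q^{-1}(\xi^0)$ of
\begin{equation}\label{eq:Lambda}
1,\quad x,\quad x^3,\quad y,\quad y^3,\quad x^2y^2 .
\end{equation}
\end{proposition}

\begin{proof}
By Propositions \ref{prop:torus} and \ref{prop:simple}, we can apply (M). We have $\dim V=r^n$. By \eqref{eq:w}, the coordinates span an $n$-dimensional subspace $U$ of the $\zeta$-eigenspace of $w$ in $\ft$, where $w$ acts on functions by composition. The space $U$ contains a regular vector.

\smallskip\noindent\emph{Exterior powers.} Here $r^n=\binom mk$, and $nr\le m$ by (S). By (EG) we have $n\le2$. Then $r^n\le\max(m,m^2/4)<\binom m2\le\binom mk$, since $m\ge4$. This is impossible.

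\smallskip\noindent\emph{Types $E_6$ and $E_7$.} The case $n=1$ is excluded by (S), since all fundamental degrees are at most $18$. There remains $E_6$ with $r=n=3$. The degrees divisible by $3$ are $6,9,12$, so $U$ is the whole eigenspace. The centralizer $C$ of $w$ then acts linearly on $\C^3=U^*$ and preserves $q^{-1}(\xi^0)$. Choose $j$ with $\xi_j^0\ne0$. The average of the cubic form $q_j$ over $C$ takes the value $\xi^0_j$ on this fibre, so it is a nonzero invariant of degree $3$. This contradicts (S), since a finite linear group and its dual have the same invariant degrees.

\smallskip\noindent\emph{Spin representations.} The set $\X$ consists of the sign vectors $(\epsilon_1,\dots,\epsilon_m)$, with the condition $\prod\epsilon_j=1$ in type $D$. The functions $\epsilon_j$ form a basis of $\ft$, on which $w$ acts as a signed permutation. We have $r=2^s$, with $m=ns$ in type $B$ and $m=ns+1$ in type $D$.

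A cycle of $w$ of length $l$ has characteristic polynomial $t^l\mp1$. It contributes at most one dimension to the $\zeta$-eigenspace, and contributes only if $r\mid2l$. Hence $n2^{s-1}\le m$. If $s\ge3$, this forces $s=3$, $n=1$ and type $D_4$, which is not on the list. So $r\in\{2,4\}$, and the bounds on $m$ give $n\ge2$.

We claim that there are linear coordinates $y_1,\dots,y_n$ such that
\begin{equation}\label{eq:grid}
q^{-1}(\xi^0)=\{y_1^r=\dots=y_n^r=1\},
\end{equation}
and such that $\ft$ is spanned by the $y_j^{\pm1}$ together with, in type $D$, the function $(y_1\cdots y_n)^{r/2}$.

Suppose that $r=4$. There are $n$ contributing cycles of even length, and $m\le2n+1$. So they all have length two, and $U$ is the whole eigenspace. After renumbering, we take
\[
y_j=\frac{\epsilon_{2j-1}\pm\sqrt{-1}\,\epsilon_{2j}}{1+\sqrt{-1}} .
\]
Then $y_j^2=\pm\epsilon_{2j-1}\epsilon_{2j}$, and the claim follows.

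Suppose that $r=2$. In type $B$ we have $U=\ft$, and we take $y_j=\epsilon_j$. In type $D$, the fibre is the image of $\X$ under a linear surjection $\theta:\C^m\to\C^{m-1}$. The $m-1$ independent quadratic forms $q_j\circ\theta$ are constant on $\X$. For $m\ge5$, the functions $1$ and $\epsilon_j\epsilon_k$ $(j<k)$ are linearly independent on $\X$, so these forms are diagonal. Their radicals all contain $\ker\theta$. This is possible for $m-1$ independent diagonal forms only if $\ker\theta$ is a coordinate axis, say the last one. We take $y_j=\epsilon_j$ for $j<m$. The claim is proved.

By \eqref{eq:grid} and Lemma \ref{lem:fibre}, the partial derivatives of $f_d$ span the same space as the $y_j^r$. A monomial of degree at least three in two or more variables has a partial derivative that still involves two variables. Hence $f_d$ is diagonal.

Let $\tilde f$ be the sum of the terms of $f$ that involve at most one variable. Since $f$ is indecomposable, $f-\tilde f$ has a nonzero leading form $g$, of degree at most $r$. By Lemma \ref{lem:pert}, the restriction of $g$ to \eqref{eq:grid} is an element of $\Lambda$ plus a sum of functions of one coordinate each.

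All exponents in $g$ are less than $r$. Its monomials are therefore distinct characters of the group \eqref{eq:grid}, each involving at least two coordinates. It follows that the type is $D$ and that $g$ is a multiple of $(y_1\cdots y_n)^{r/2}$. The bound $\deg g\le r$ gives $n=2$, and $m\ge5$ then gives $r=4$ and $m=5$. All assertions follow.
\end{proof}

\subsection{The exceptional quintics}

\begin{proposition}\label{prop:exc}
For $a\ne0$, the group $G'$ of $f_{a,b,c}$ is $\Spin_{10}$.
\end{proposition}

\begin{proof}
By Remark \ref{rem}(iii) and Propositions \ref{prop:form} and \ref{prop:min}, it suffices to exclude $\SL_{16}$. We construct a nonzero subconnection of $\A_K\otimes\A_K$ that contains neither the symmetric nor the exterior square.

Write the variables of the two factors as $(x+u,y+v)$ and $(x-u,y-v)$, and put
\[
\Phi=\tfrac12\big(f(x+u,y+v)+f(x-u,y-v)\big)-f(x,y),\qquad h=4xy-a^2 .
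\]
Subtracting the defining relations of the two factors shows that the images of $\partial_u+2\Phi_u$ and $\partial_v+2\Phi_v$ vanish in $\A\otimes\A$. Expanding gives
\begin{align*}
\Phi={}&xu^4+au^2v^2+yv^4+ah\,uv\\
&+\big(2x^3+ay^2+bx+\tfrac{ac}2\big)u^2+\big(2y^3+ax^2+cy+\tfrac{ab}2\big)v^2 .
\end{align*}
From this one obtains the identity
\begin{equation}\label{eq:key}
av\,\Phi_u-2xu\,\Phi_v=h\,Q,\qquad Q=-2uv(v^2+y^2)-2axu^2+a^2v^2-cuv .
\end{equation}
Twice the left side equals $(\partial_u+2\Phi_u)(av)-(\partial_v+2\Phi_v)(2xu)$, so its class is zero. On classes of polynomials not involving $\xi$, the operators $\nabla_1,\nabla_2$ act as $-2x,-2y$. Hence
\begin{equation}\label{eq:wave}
(\nabla_1\nabla_2-a^2)[Q]=0 .
\end{equation}

Take $z_i=(\alpha,\beta)$ and $z_j=-z_i$. By Lemma \ref{lem:phase}(2), the term of degree four in $(\ell_i\otimes\ell_j)[Q]$ is $-2\alpha\beta^3\ne0$. So $[Q]\ne0$.

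Next take $z_j=\sqrt{-1}\,z_i$, and write $(I_i\otimes I_j)[Q]=e^{S_i+S_j}\rho$ with $\rho\in L$. The operator $\partial_{\xi_1}\partial_{\xi_2}-a^2$ multiplies the leading term of $\rho$ by the product of the two coordinates of $z_i+z_j$. This product is nonzero, so \eqref{eq:wave} gives $\rho=0$.

Thus $I_i\otimes I_j$ vanishes on the subconnection generated by $[Q]$. It vanishes on neither the symmetric nor the exterior square, since $\ell_i$ and $\ell_j$ are independent. This subconnection is the one we required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Propositions \ref{prop:form}, \ref{prop:min} and \ref{prop:exc}, it remains to show that $G'=\Spin_{10}$ forces $f$ to be exceptional.

By Proposition \ref{prop:min}, we may assume $f_5=(x^5+y^5)/5$. A translation removes the monomials $x^4$ and $y^4$, and we discard the affine part. Let $a$, $b/3$, $c/3$ be the coefficients of $x^2y^2$, $x^3$, $y^3$. Then $a\ne0$.

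Both $f$ and $f_{a,b,c}$ have group $\Spin_{10}$. By Proposition \ref{prop:min} and Remark \ref{rem}(iii), both have the space $\Lambda$ spanned by \eqref{eq:Lambda}. Suppose that they differ, and let $g$ be the leading form of the difference. It has degree $2$, $3$ or $4$, and by Lemma \ref{lem:pert} its restriction to the fibre lies in $\Lambda$. Comparing characters shows that $g$ is a linear combination of $x^4$, $y^4$, $x^2y^2$, $x^3$ and $y^3$. These five coefficients of the difference vanish by construction. Hence $f=f_{a,b,c}$.
\end{proof}

\section{Applications}

\subsection{Correlation functions on a lattice}

Consider a finite connected graph with $n$ vertices, and an action
\[
\mathcal S(\phi)=\sum_{v}W_v(\phi_v)-\sum_{\text{edges }vw}J_{vw}\phi_v\phi_w .
\]
Here all $J_{vw}$ are nonzero, and the $W_v$ are real polynomials of the same even degree $d\ge4$ with positive leading coefficients. For $d=4$ this includes the usual translation invariant $\phi^4$ theory, with any mass and any positive coupling. Put
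\[
Z(\xi)=\int_{\R^n}e^{-\mathcal S(\phi)-\xi\cdot\phi}\,d\phi .
\]

\begin{corollary}\label{cor:lattice}
For $f=-\mathcal S$ one has $G'=\SL_N$. The $(d-1)^n$ functions $\partial^\alpha Z$ with $0\le\alpha_v\le d-2$ are algebraically independent over $\C(\xi)$. The differential ideal of all algebraic differential equations for $Z$ over $\C(\xi)$ is generated by the Schwinger--Dyson equations
\[
\big(\mathcal S_{,v}(-\partial_\xi)+\xi_v\big)Z=0 .
\]
\end{corollary}

\begin{proof}
The graph is connected, so $f$ is indecomposable by Remark \ref{rem}(iii). Its degree is even, so it is neither symmetric nor exceptional. Thus $G'=\SL_N$.

The cycle $\R^n$ gives a nonzero vector of $V$, whose orbit has dimension $N$. By the Galois correspondence, its periods generate a field of transcendence degree $N$ over $K$. The monomials $\phi^\alpha$ with $0\le\alpha_v\le d-2$ form a basis of $\A$, which proves the independence.

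Finally, the ring of differential polynomials modulo the Schwinger--Dyson equations is $\mathrm{Sym}_K\A_K$. We have just shown that evaluation at $Z$ is injective on it.
\end{proof}

\subsection{Exponential sums}\label{sec:sums}

Let $f\in\Z[x]$ satisfy the hypotheses of Theorem \ref{thm:main} over $\C$, and let $\psi$ be a nontrivial additive character of $\mathbb F_p$. For large $p$, the sums
\[
T_p(\xi)=\sum_{x\in\mathbb F_p^n}\psi\big(f(x)-\xi\cdot x\big)
\]
are, up to the sign $(-1)^n$, the traces of a lisse $\ell$-adic sheaf $\F$ on $\mathbb A^n$. It has rank $N$ and is pure of weight $n$ \cite[\S3.7]{D}. As the Fourier transform of a sheaf of rank one, it is geometrically irreducible. Let $H$ be its geometric monodromy group. The identity component $H^0$ is semisimple \cite[1.3.9]{D}.

\begin{theorem}\label{thm:sums}
For all sufficiently large $p$, the linear group $H^0$ is the group $G'$ of Theorem \ref{thm:main}, and $H$ is generated by $H^0$ and scalars. If $G'$ is not orthogonal, the numbers $p^{-n/2}|T_p(\xi)|$, $\xi\in\mathbb F_p^n$, become distributed as $p\to\infty$ like $|\operatorname{tr}g|$, for $g$ Haar-random in a maximal compact subgroup of $G'$.
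\end{theorem}

\begin{proof}
\emph{Scalars.} The group $H/H^0$ has no nontrivial quotient of order prime to $p$. For large $p$, it therefore fixes each isotypic component of $H^0$ and induces no outer automorphism of $H^0$. So $H=H^0C$, where the centralizer $C$ is finite. By Jordan's theorem, $C$ has an abelian normal subgroup of index bounded in terms of $N$. We may assume that this subgroup contains the centre of $H^0$. For large $p$ it is then all of $C$, and $C$ is scalar by Schur's lemma.

\emph{Comparison of moments.} Let $M_k$ denote the dimension of the commutant of a group in the $k$-th tensor power of its representation. We claim that $M_k(H)=M_k(G)$ for fixed $k$ and large $p$. Let $Y$ be the linear space
\[
x^{(1)}+\dots+x^{(k)}=x^{(k+1)}+\dots+x^{(2k)}
\]
in $(\mathbb A^n)^{2k}$, and put $\Psi=\sum_{j\le k}f(x^{(j)})-\sum_{j>k}f(x^{(j)})$ on $Y$. The K\"unneth formula and integration over $\xi$ give
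\[
M_k(H)=\dim H^{2kn}_c\big(Y_{\bar{\mathbb F}_p},\mathcal L_\psi(\Psi)\big).
\]
The same computation gives $M_k(G)$ in terms of de Rham cohomology with compact support twisted by $e^\Psi$.

Push forward by $\Psi$ to the affine line, and consider the perverse cohomology sheaves of $R\Psi_!\bar{\mathbb Q}_\ell$. For large $p$ they are tame, and they have the same ranks and dimensions of vanishing cycles as over $\C$. This follows from generic base change and \cite[\S4.7]{K5}.

A tame perverse sheaf on the line, twisted by $\mathcal L_\psi$, has compactly supported cohomology only in degree zero. By the Grothendieck--Ogg--Shafarevich formula, its dimension is the total dimension of the vanishing cycles. The same holds for a regular holonomic module twisted by $e^t$, by the de Rham index formula. This proves the claim.

\emph{Identification of $H^0$.} If $G'=\SL_N$, then $M_2(H^0)=2$. So $\mathfrak{sl}_N$ is irreducible under $H^0$, and $H^0=\SL_N$.

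Suppose that $f$ is symmetric and $N>2$. Its centre is unique, hence rational, and we may assume that $f$ is odd. Then $H^{2n}_c(\mathbb A^n,\F^{\otimes2})$ is, up to a Tate twist, the top cohomology of the space $x^{(1)}+x^{(2)}=0$. Interchanging the factors acts on it by the K\"unneth sign $(-1)^n$. So $H^0\subset G'$. The equality $M_2(H^0)=3$ shows that $\g'$ is irreducible under $H^0$, and hence $H^0=G'$.

Suppose that $f$ is exceptional. For the half-spin representation, the dimensions of the irreducible summands are
\[
16^{\otimes2}=10+120+126,\qquad
16^{\otimes3}=2\cdot16+3\cdot144+560+672+2\cdot1200 .
\]
Thus $M_2(H^0)=3$ and $M_3(H^0)=19$. A tensor product has $M_2\ge4$, so $H^0$ is simple. If the representation were self-dual, the preceding argument would give $\SO_{16}$ or $\Sp_{16}$, for which $M_3=15$. The only irreducible representations of dimension $16$ of simple groups that are not self-dual are those of $\SL_{16}$ and $\Spin_{10}$. The first has $M_2=2$, so $H^0=\Spin_{10}$.

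\emph{Distribution.} Outside the orthogonal case, the normalizer of $G'$ is generated by $G'$ and scalars. Frobenius therefore acts trivially on the geometric invariants of $(\F\otimes\F^\vee)^{\otimes k}$. The comparison above applies in every cohomological degree, so the Betti numbers of this sheaf are bounded independently of $p$. The trace formula and Deligne's bound \cite[3.3.1]{D} give
\[
p^{-n}\sum_\xi\big|p^{-n/2}T_p(\xi)\big|^{2k}=M_k(G')+O_{f,k}(p^{-1/2}).
\]
These moments determine the limit measure on $[0,N]$.
\end{proof}

\appendix
\section{Formal stationary phase}

We prove Lemma \ref{lem:phase}. Fix $i$, and write $x_*,S,H,\delta$ for $x_i,S_i,H_i,\delta_i$. With new variables $u=(u_1,\dots,u_n)$,
\[
f(x_*+u)-\xi\cdot(x_*+u)=S+\tfrac12u^{\mathsf T}Hu+R(u),
\]
where $R$ contains only terms of order at least three in $u$. For $F\in L[u]$, define the Gaussian mean
\[
\langle F\rangle=\exp\big(-\tfrac12\partial_u^{\mathsf T}H^{-1}\partial_u\big)F\,\big|_{u=0}.
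\]
Let $D=\partial_{\xi_j}$ act on the coefficients. The usual identities for Gaussian integrals are algebraic in $H$, so they hold here:
\begin{align}
\big\langle(\partial_{u_k}+(Hu)_k)F\big\rangle&=0,\label{eq:g1}\\
D\big(\delta^{-1}\langle F\rangle\big)&=\delta^{-1}\big\langle DF+\tfrac12\,u^{\mathsf T}(DH)u\,F\big\rangle.\label{eq:g2}
\end{align}

Give each $u_k$ the degree $1-d/2$. The entries of $H^{-1}$ have degree at most $2-d$, so the mean does not raise degrees. It therefore extends to series whose terms have degrees tending to $-\infty$. The part of $R$ of order $m$ in $u$ has degree at most $d-md/2$. So $R$ has degree at most $-d/2$, and we can define
\[
\ell_i(P)=\big\langle P(x_*+u,\xi)\,e^{R(u)}\big\rangle,\qquad P\in\C[x,\xi].
\]

By \eqref{eq:g1}, this map kills the images of the operators $\partial_{x_k}+f_{,k}-\xi_k$, so it factors through $\A$. By \eqref{eq:g2},
\[
D\big(e^S\delta^{-1}\ell_i(P)\big)
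=e^S\delta^{-1}\Big(\ell_i(\nabla_jP)+\sum_k(Dx_*)_k\,\ell_i\big((\partial_{x_k}+f_{,k}-\xi_k)P\big)\Big).
\]
The sum vanishes, which proves (1). The leading term comes from $u=0$, which proves (2). The construction uses only $x_i$ and rational operations over $K$, and $\Gamma$ preserves degrees. This proves (3).\qed

\begin{thebibliography}{JKLM}
\bibitem[BE]{BE} S.~Bloch, H.~Esnault, \emph{Homology for irregular connections}, J. Th\'eor. Nombres Bordeaux 16 (2004).
\bibitem[B]{B} N.~Bourbaki, \emph{Groupes et alg\`ebres de Lie}, Chapitres 7 et 8.
\bibitem[D]{D} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem[E]{E} P.~Erd\H os, \emph{On a Diophantine equation}, J. London Math. Soc. 26 (1951).
\bibitem[GRW]{GRW} F.~Gasparotto, A.~Rapakoulias, S.~Weinzierl, \emph{Non-perturbative computation of lattice correlation functions by differential equations}, arXiv:2210.16052.
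\bibitem[Gy]{Gy} K.~Gy\H ory, \emph{On the diophantine equation $\binom nk=x^l$}, Acta Arith. 80 (1997).
\bibitem[H1]{H1} M.~Hien, \emph{Periods for irregular singular connections on surfaces}, Math. Ann. 337 (2007).
\bibitem[H2]{H2} M.~Hien, \emph{Periods for flat algebraic connections}, Invent. Math. 178 (2009).
\bibitem[HR]{HR} M.~Hien, C.~Roucairol, \emph{Integral representations for solutions of exponential Gauss--Manin systems}, Bull. Soc. Math. France 136 (2008).
\bibitem[JKLM]{JKLM} A.~Javanpeykar, T.~Kr\"amer, C.~Lehn, M.~Maculan, \emph{The monodromy of families of subvarieties on abelian varieties}, Duke Math. J. 174 (2025).
\bibitem[K1]{K1} N.~Katz, \emph{On the calculation of some differential Galois groups}, Invent. Math. 87 (1987).
\bibitem[K2]{K2} N.~Katz, \emph{On the monodromy groups attached to certain families of exponential sums}, Duke Math. J. 54 (1987).
\bibitem[K3]{K3} N.~Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Studies 124 (1990).
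\bibitem[K4]{K4} N.~Katz, \emph{Moments, monodromy, and perversity}, Ann. of Math. Studies 159 (2005).
\bibitem[K5]{K5} N.~Katz, \emph{Sommes exponentielles}, Ast\'erisque 79 (1980).
\bibitem[LS]{LS} B.~Lawrence, W.~Sawin, \emph{The Shafarevich conjecture for hypersurfaces in abelian varieties}, arXiv:2004.09046.
\bibitem[PS]{PS} M.~van der Put, M.~Singer, \emph{Galois theory of linear differential equations}, Springer (2003).
\bibitem[Sa]{Sa} J.~C.~Sampedro, \emph{Sequential exponential-motivic periods in spatially cut-off $\phi^4_2$}, arXiv:2610.04148.
\bibitem[Sp]{Sp} T.~A.~Springer, \emph{Regular elements of finite reflection groups}, Invent. Math. 25 (1974).
\bibitem[W]{W} S.~Weinzierl, \emph{Correlation functions on the lattice and twisted cocycles}, arXiv:2003.05839.
\end{thebibliography}

\end{document}
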